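# Symbolic dynamics and universality of Poincaré maps in the logistic equation with two delays

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the logistic (Hutchinson–Wright) equation with two delays. Its feedback is monotone and negative in both delayed arguments, and with one delay the Poincaré–Bendixson theorem of Mallet-Paret and Sell excludes chaos. We prove that, on an open and unbounded set of parameters, a Poincaré map of the two-delay equation contains the full shift on two symbols. We then show that this three-parameter family is universal: every diffeomorphism of every closed manifold is, up to an arbitrarily small $C^1$ error, an iterate of the Poincaré map restricted to an embedded copy of the manifold. The proofs use no numerical computation.

## 1 Introduction

The subject of this paper is the Delay Differential Equation (DDE)
$$N'(t)=N(t)\bigl(1-N(t-r)-bN(t-\tau)\bigr),\qquad b>0,\quad \tau>r>0. \tag{1}$$
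Every logistic equation with two discrete delays and positive coefficients can be scaled to this form. For $x=\ln N$ it reads
$$x'(t)=1-e^{x(t-r)}-be^{x(t-\tau)}, \tag{2}$$
so the right-hand side is strictly decreasing in each delayed value.

For $b=0$ this is the equation of Hutchinson and Wright [1, 2]. It obeys the Poincaré–Bendixson theorem [3], so its recurrent solutions are stationary or periodic. The case $b>0$ has been studied for over forty years. To our knowledge it has remained open whether (1), or any scalar equation with monotone negative feedback through two constant delays, can be chaotic.

We answer this question and show that the second delay allows dynamics of any finite dimension. For an integer $k\ge1$ and $\delta>0$, let $\mathcal R_k(\delta)$ be the open set of parameters $(r,b,\tau)$ with $r>1$ and
$$\delta^{-1}re^{-2r}<b<\delta e^{-r},\qquad \tau=k\bigl(e^r-\theta be^{2r}\bigr)\ \text{ for some }\theta\in(\tfrac13,\tfrac23). \tag{3}$$
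It contains the points $b=2r^2e^{-2r}$, $\tau=k(e^r-r^2)$ for all large $r$. We prove two results.

- For small $\delta$ and all parameters in $\mathcal R_1(\delta)$, a first return map $P$ of (1) is conjugate, on a compact invariant set, to the full two-sided shift on two symbols (Theorem 12).
- Let $\Theta$ be a diffeomorphism of a closed $d$-manifold and let $k\ge2d+3$. For small $\delta$ and all parameters in $\mathcal R_k(\delta)$, an iterate of $P$ preserves an embedded copy of the manifold and acts on it by a map as $C^1$-close to $\Theta$ as we wish (Theorem 13).

The plan is the following. In Section 2 we describe solutions made of well separated pulses by a scalar recurrence and small infinite dimensional tails. In Section 3 we solve the resulting system for any sequence of symbols. In Section 4 we treat the symbols as controls and show that they generate all vector fields. The two theorems are proved in Section 5.

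### 1.1 The results in the context of earlier work

Nussbaum [4] studied periodic solutions of equations with two lags, and Kiss and Lessard [5] proved coexistence of periodic solutions with computer assistance. Braddock and van den Driessche [6] analysed the linear stability of (1) and found limit cycles with several loops numerically. Local bifurcations for two delays are treated in [7, 8, 9]; see also the survey [10]. Chaos in negative feedback systems was observed numerically by Glass and Malta [11] for more than two loops, and later for two loops [12].

The proofs of chaos in scalar DDEs with one constant delay necessarily use non-monotone feedback. Lani-Wayda and Walther [13] constructed such a nonlinearity with negative feedback. Recently Hénot, Lessard and Mireles James [14] gave a computer assisted proof for the Mackey–Glass equation.

Hale [15] and Rybakowski [16] realized prescribed dynamics on centre manifolds of scalar DDEs. There the nonlinearity is adapted to the target, and the number of delays grows with the dimension. With too few delays, the flows near an equilibrium are restricted [17]. In Theorem 13 the nonlinearity is a fixed quadratic, there are two delays, and only three numbers are chosen. Approximation by high iterates is close to Turaev's notion of universality [18].

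We use several known ideas.

- The shape of the pulse for $b=0$ and large $r$ is classical [19].
- Maps for the intervals between pulses appear, for phase oscillators with delayed kicks, in [20].
- Our gluing of pulses is in the spirit of Lin [21], and our use of symbols is that of the anti-integrable limit [22].
- Splitting a solution into finitely many coordinates and a bounded tail, and using the smoothing of the equation to control shifts of time, are techniques found in the work of Szczelina and Zgliczyński [23].
- The differentiability argument in Section 3 comes from centre manifold theory [24].
- The passage from a dense Lie algebra to approximation of diffeomorphisms is known in control theory [25].

### 1.2 Notation

We write $N_t(s)=N(t+s)$, $s\in[-\tau,0]$, for the segments of a solution. We put $\Sigma=\{-1,1\}^{\mathbb Z}$ and $(\operatorname{sh}\sigma)_n=\sigma_{n+1}$. We use the functions
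$$\gamma(s)=e^{s-e^s},\qquad G(s)=1-e^{-e^s},\qquad \rho(x)=\frac1{1+e^{-x}},\qquad g(y)=\ln\frac y{1-y},$$
so that $G'=\gamma$ and $g=\rho^{-1}$.

The integer $k$ is fixed, the parameters lie in $\mathcal R_k(\delta)$, and $\delta$ is small. Constants $C$ depend only on $k$. The symbols $O(\cdot)$ and $o(1)$ refer to $\delta\to0$ and are uniform in the parameters and in $\sigma\in\Sigma$. A map is $o(1)$ *in $C^1$* if it is continuously differentiable and both its values and its derivative are uniformly $o(1)$. The same convention applies to $O(\cdot)$.

## 2 Finite dimensional description of pulse trains

### 2.1 Basic definitions

We put
$$M=e^r,\qquad \kappa=bM,\qquad K=\kappa M,\qquad \varepsilon=1/K,\qquad L=\tfrac23M,\qquad I=[-L,L].$$
Then (3) says that
$$\kappa<\delta,\qquad \varepsilon r<\delta,\qquad \tau=k(M-\theta K). \tag{4}$$
In particular $M/r>\delta^{-2}$, so $r\to\infty$ as $\delta\to0$. Also $1/M=\kappa\varepsilon=o(\kappa)$. The function $u=N/M$ satisfies
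$$u'(t)=u(t)\bigl(1-Mu(t-r)-\kappa u(t-\tau)\bigr). \tag{5}$$

**Definition 1.** The section $S$ is the set of positive $\phi\in C([-\tau,0])$ with $\phi(0)=Me^{-L}$ and $\phi(-r)+b\phi(-\tau)<1$. By $P$ we denote the first return map of (1) to $S$.

Thus $N_t\in S$ means that $N$ crosses the level $Me^{-L}$ at time $t$ with positive derivative.

### 2.2 Outline of the method

This subsection is motivation only. We look for solutions $u(t)\approx\sum_n\gamma(t-t_n)$. Through the second delay, the pulse at $t_{n-k}$ acts on the pulse at $t_n$ with the lead $s_n=t_n-t_{n-k}-\tau$. If $0<s_n<r$, it lowers the mass of that pulse, and the next pulse comes earlier. To leading order,
$$t_{n+1}-t_n=M-K\bigl(\rho(s_n)-\rho(s_n-r)\bigr).$$
Although the feedback is monotone, this response is not. It rises near $s_n=0$ and falls near $s_n=r$, and both flanks are steep because $K\gg r$. The symbol $\sigma_n$ will record which flank is used.

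### 2.3 A single pulse under forcing

Let $w(s)=\min(e^s,e^{-s/5})$. Let $X$ be $C(I)$ with the norm $\|p\|=\sup|p|/w$, and let $X_0$ be $C(I)$ with the supremum norm. Note that $\|\gamma\|\le1$. Functions on $I$ are extended by zero, and $Jp(s)=\int_{-\infty}^sp$.

Put $H(s)=MG(s-r)$. The function $1-e^{-x}$ is concave and $G(1)>0.93$, so
$$\tfrac13\min(e^s,M)\le H(s)\le e^s,\qquad H(s)\ge0.93M\ \text{ for }s\ge r+1. \tag{6}$$
For $s\le r+1$ we have $H\ge e^s/3$, and for $r+1\le s\le L$ we have $0.9H\ge6s/5$. Hence $e^{s-0.9H}\le Cw$ on $I$. Moreover $\int_{-\infty}^sw\le10G(s)$. Therefore, on $I$,
$$(1+H)^2e^{s-0.95H}\le Cw(s),\qquad M|Jp(s-r)|\le10\|p\|H(s). \tag{7}$$

**Lemma 1.** *There is a smooth map $Q$ into $X$, defined on a ball about $0\in X_0$ of radius independent of the parameters, such that $p=Q(f)$ solves*
$$p(s)=\exp\bigl(s-MJp(s-r)-f(s)\bigr),\qquad s\in I. \tag{8}$$
*As maps of $h\in X_0$ with $\|h\|_\infty\le2$, we have in $C^1$*
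$$Q(\kappa h)=\gamma+O(\kappa),\qquad \frac1\kappa\Bigl(1-\int_IQ(\kappa h)\Bigr)=\lambda(h)+o(1), \tag{9}$$
*where $\lambda(h)=\int_I\gamma(t)\bigl(h(t)-h(t-r)\bigr)\,dt$.*

**Proof:** Denote the right-hand side of (8) by $\Psi(p,f)$. We have $0\le H(s)-MJ\gamma(s-r)\le Me^{-L}$. So for $\|p-\gamma\|\le1/200$ and $\|f\|_\infty\le1$ we get $|\Psi|\le Ce^{s-0.95H}$. Each differentiation in $(p,f)$ contributes a factor bounded by $C(1+H)$. By (7), $\Psi$ and its first two derivatives are uniformly bounded as maps into $X$.

Let $\Gamma=\Psi(\gamma,0)$. Since $0\le e^s-H\le e^{2s}/M$, we obtain from (6)
$$|e^{s-H}-\gamma|\le e^{s-H}\min(1,e^{2s}/M)\le9e^{s-H}H^2/M.$$
Thus $\|\Gamma-\gamma\|=O(1/M)$.

The operator $A=D_p\Psi(\gamma,0)$ is given by $Ap(s)=-\Gamma(s)MJp(s-r)$. It satisfies $|Ap|\le C\|p\|\min(e^{2s},w)$, whence
$$M|J(Ap)(s-r)|\le C\|p\|\min(e^{2s}/M,M)\le C\|p\|H^2/M.$$
By (7), $\|A^2\|=O(1/M)$. Consequently $(Id-A)^{-1}=Id+A+O(1/M)$.

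The derivative in $p$ of the map $p\mapsto p-(Id-A)^{-1}(p-\Psi(p,f))$ vanishes at $(\gamma,0)$. By the bounds above, this map is a contraction of a fixed small ball about $\gamma$, for $f$ in a fixed small ball. Its fixed point $Q(f)$ has uniformly bounded first and second derivatives, and
$$Q(0)=\gamma+O(1/M),\qquad DQ(0)h=-(Id+A)(\gamma h)+O(\|h\|_\infty/M).$$
This gives the first part of (9).

Since $M\gamma(t-r)=H'(t)$, Fubini's theorem yields
$$-\int_IA(\gamma h)=\int_Ih(t-r)\Bigl[H'(t)\int_t^L\Gamma\Bigr]dt.$$
The bracket converges pointwise to $e^te^{-e^t}=\gamma(t)$. It is also bounded by $Cw(t)$. Indeed, $0\le H'\le H$, so for $t\le0$ it is at most $Ce^t$, and for $t\ge0$ it is at most $\int_t^LH\Gamma\le Ce^{-t/5}$. The bracket therefore converges in $L^1$, and
$$\int_IDQ(0)h=-\lambda(h)+o(1)\|h\|_\infty.$$
The second part of (9) now follows from Taylor's formula, because $\int_IQ(0)=1+O(1/M)$ and $1/M=o(\kappa)$. ∎

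### 2.4 Trains of pulses

Fix a smooth nondecreasing function $\psi$ with $\psi=0$ on $(-\infty,0]$ and $\psi=1$ on $[1,\infty)$.

**Definition 2.** A *train* consists of $\sigma\in\Sigma$ and sequences $x_n\in[-3,3]$, $y_n\in[0,1]$ and $\varphi_n\in X$ with $\|\varphi_n\|\le1$, where $n\in\mathbb Z$. With a train we associate
$$T_n=M-Ky_n,\qquad p_n=\gamma+\sqrt\kappa\,\varphi_n,\qquad s_n=\tfrac r2+\sigma_n\bigl(x_n-\tfrac r2\bigr), \tag{10}$$
the times $t_0=L$, $t_{n+1}=t_n+T_n$, $a_n=t_n-L$, and the functions
$$\chi_n(t)=\psi\bigl(t-\tfrac{t_{n-1}+t_n}2\bigr)-\psi\bigl(t-\tfrac{t_n+t_{n+1}}2\bigr),\qquad u(t)=\sum_n\chi_n(t)\,p_n(t-t_n),$$
$$V_n(s)=\int_{-L}^s\bigl[Mu(t_n+s'-r)+\kappa u(t_{n-k}+s_n+s')\bigr]ds',\qquad s\in I. \tag{11}$$

The $\chi_n$ form a partition of unity, and $\chi_n$ is supported in $t_n+[-M/2,M/2+1]$. The function $V_n$ depends only on
$$\zeta_n=\bigl(\sigma_n,\ x_n,\ (\varphi_j,y_j)_{n-k-1\le j\le n+1}\bigr).$$

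**Remark 2.** A shift of a continuous function need not be differentiable with respect to the shift, but a shift of its primitive is. Let $c(s,\alpha)$ be smooth and vanish for $s$ outside a compact subset of $(-L,L)$. Then
$$(p,\alpha,\beta)\mapsto\int_{-\infty}^{\,\cdot\,+\beta}c(s,\alpha)p(s)\,ds$$
is a $C^1$ map into the bounded continuous functions, because $cp$ is uniformly continuous. Its derivative involves only values of $p$.

**Lemma 3.** *There are maps $\Phi$ and $E$, independent of $n$ and $o(1)$ in $C^1$, such that the equations*
$$\varphi_n=\Phi(\zeta_n),\qquad y_n=\rho(x_n)+E(\zeta_n) \tag{12}$$
*imply*
$$p_n(s)=e^{s-V_n(s)}\ \text{ on }I,\qquad T_n=V_n(T_n-L). \tag{13}$$

**Proof:** Call a function of $\zeta_n$ *negligible* if it is $O(M^{-j})$ in $C^1$ for every $j$. Put $\chi(s)=\psi(s+M/3)-\psi(s-M/3)$.

For $|s|\le3M/4$, the difference $u(t_j+s)-\chi(s)p_j(s)$ is a sum of three terms. They are $p_{j-1}(s+T_{j-1})$, $p_j(s)$ and $p_{j+1}(s-T_j)$, each multiplied by a smooth cut-off with bounded derivatives. Where the cut-off is nonzero, the argument of the profile has modulus between $M/5$ and $M/2+1$. There the profile is bounded by $2e^{-M/25}$.

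In (11) we have $|s'-r|\le3M/4$ and $|s'+s_n|\le3M/4$. By Remark 2, the integrals of these three terms are negligible. So is $MJ((\chi-1)p_n)(\cdot-r)$. Hence, in $X_0$,
$$f_n:=V_n-MJp_n(\cdot-r)=\kappa J(\chi p_{n-k})(\cdot+s_n)+\text{negligible}. \tag{14}$$
The same estimates show that the number $f_n(T_n-L)$ is $O(\kappa)$ in $C^1$. By (10) and Remark 2,
$$h_n:=f_n/\kappa=G(\cdot+s_n)+o(1)\quad\text{in }C^1.$$

Define $\Phi$ and $E$ by
$$\Phi(\zeta_n)=\frac{Q(f_n)-\gamma}{\sqrt\kappa},\qquad \rho(x_n)+E(\zeta_n)=\frac{1-JQ(f_n)(T_n-L-r)}\kappa-\varepsilon f_n(T_n-L).$$
The first equation of (12) says that $p_n=Q(f_n)$, which gives the first equation of (13). The second equation of (12), multiplied by $K$, then says that $M-T_n=M-V_n(T_n-L)$.

It remains to estimate $\Phi$ and $E$. By (9), $\Phi=O(\sqrt\kappa)$ in $C^1$. Since $T_n-L-r\ge M/5$, the integral of $Q(f_n)$ over $[T_n-L-r,L]$ is negligible. Thus (9) gives, in $C^1$,
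$$\rho(x_n)+E(\zeta_n)=\lambda(h_n)+o(1)=\int_{\mathbb R}\gamma(t)\bigl(G(t+s_n)-G(t+s_n-r)\bigr)dt+o(1).$$
The substitution $v=e^t$ shows that $\int_{\mathbb R}\gamma(t)G(t+s)\,dt=\rho(s)$. For both values of $\sigma_n$ we have
$$\rho(s_n)-\rho(s_n-r)=\rho(x_n)-\rho(x_n-r).$$
Finally, $\rho(x_n-r)=O(1/M)$ in $C^1$. ∎

**Lemma 4.** *Assume that a train satisfies, for all $n$, equations (12) and*
$$y_{n-k}+\dots+y_{n-1}=k\theta-\varepsilon s_n. \tag{15}$$
*Then $N=Mu$ is a bounded positive solution of (1) on $\mathbb R$, and $N_t\in S$ if and only if $t=a_n$ for some $n$.*

**Proof:** By (4) and (10), equation (15) means that $s_n=t_n-t_{n-k}-\tau$. Hence $V_n(s)=\int_{a_n}^{t_n+s}B$, where $B(t)=Mu(t-r)+\kappa u(t-\tau)$. Now (13) reads
$$p_n(t-t_n)=\exp\Bigl(-L+\int_{a_n}^t(1-B)\Bigr),\qquad \int_{a_n}^{a_{n+1}}(1-B)=0.$$
So all the shifted profiles are restrictions of one function. Since $\sum\chi_n=1$ and $a_0=0$, we get
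$$u(t)=\exp\Bigl(-L+\int_0^t(1-B)\Bigr). \tag{16}$$
Thus $u$ solves (5).

To find the crossings, consider $\ln u(t_n+s)=s-V_n(s)$ for $s\in[-L,T_n-L]$. It equals $-L$ at both ends. By (7) and the proof of Lemma 3,
$$V_n=(1+o(1))H+o(1),\qquad V_n'(s)=M(\chi p_n)(s-r)+o(1).$$
Together with (6) this gives the following.

- For $s\le-1$ and for $s\ge M/5$, we have $V_n'<1/2$, so $u$ has positive derivative.
- For $-1\le s\le r-1$, we have $\ln u\ge-1-0.4M>-L$.
- For $|s-r|\le1$, we have $V_n'\ge M/10$, so $u$ has negative derivative.
- For $r+1\le s\le M/5$, we have $\ln u\le-0.7M<-L$.

The only upward crossings of the level $-L$ are therefore at the end points. ∎

## 3 Solutions with a prescribed sequence of symbols

### 3.1 The fixed point problem

Equations (12) and (15) leave $k-1$ degrees of freedom. We describe them by a point of
$$W=\Bigl\{\xi\in\mathbb R^k:\sum_i\xi_i=0\Bigr\},\qquad\text{and put}\qquad \Omega=\{\xi\in W:\max_i|\xi_i|<\tfrac18\}.$$

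Given $\sigma$, $\xi\in W$ and $x\in[-3,3]^{\mathbb Z}$, let $y\in\mathbb R^{\mathbb Z}$ be the unique solution of (15) with $y_i=\theta+\xi_i$ for $1\le i<k$. Then
$$y_k=\theta+\xi_k-\varepsilon s_{k+1},\qquad y_n-y_{n-k}=\varepsilon(s_n-s_{n+1}). \tag{17}$$
For $n\equiv i \pmod k$ this gives
$$y_n=\theta+\xi_i+\varepsilon\sum_{|j|\le|n|+k+1}c_{nj}s_j \tag{18}$$
with constants $|c_{nj}|\le3$.

Fix a smooth map $y\mapsto\hat y$ of $\mathbb R$ into $[\frac18,\frac78]$ which has bounded derivative and is the identity on $[\frac16,\frac56]$. Let $\hat\zeta_n$ be $\zeta_n$ with each $y_j$ replaced by $\hat y_j$. On sequences $z=(x_n,\varphi_n)_{n\in\mathbb Z}$ with $|x_n|\le3$ and $\|\varphi_n\|\le1$, define
$$\mathcal T(z;\sigma,\xi)_n=\bigl(g(\hat y_n-E(\hat\zeta_n)),\ \Phi(\hat\zeta_n)\bigr).$$

**Proposition 5.** *The map $\mathcal T(\cdot\,;\sigma,\xi)$ has a unique fixed point $z(\sigma,\xi)$. Each coordinate $z_n$ is continuous in $(\sigma,\xi)$ and of class $C^1$ in $\xi$, with $\|D_\xi z_n\|\le C2^{|n|}$.*

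**Proof:** For $\beta=2,3$ let $\|z\|_\beta=\sup_n\beta^{-|n|}(|x_n|+\|\varphi_n\|)$. The domain of $\mathcal T$ is convex and complete for $\|\cdot\|_2$. It is mapped into itself because $g(7/8)=-g(1/8)<2$.

Each coordinate of $\mathcal T$ is a $C^1$ function of $\xi$ and of finitely many $z_j$. Denote by $D\mathcal T$ the coordinatewise derivative. By (18), the linear part of $x\mapsto y$ has norm $O(\varepsilon)$ for both weights. With Lemma 3 this gives $\|D_z\mathcal T\|_\beta=o(1)$ and $\|D_\xi\mathcal T\|_\beta\le C$.

So the fixed point exists, is unique, and is Lipschitz in $\xi$ for $\|\cdot\|_2$ with constant $C$. If $\sigma$ and $\sigma'$ agree for $|n|\le m$, the corresponding maps $\mathcal T$ differ by at most $C2^{-m}$. This gives continuity in $\sigma$.

Fix $\sigma$. Let $\Delta z=z(\xi+a)-z(\xi)$ and $R=\Delta z-D_z\mathcal T\,\Delta z-D_\xi\mathcal T\,a$. Each coordinate of $R/|a|$ tends to zero as $a\to0$, and $\|R\|_2\le C|a|$. Hence $\|R\|_3/|a|\to0$. Therefore $z$ is differentiable for $\|\cdot\|_3$, with derivative
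$$\dot z=(Id-D_z\mathcal T)^{-1}D_\xi\mathcal T,\qquad \|\dot z\|_2\le C.$$

Finally, as $\xi'\to\xi$, the expression $(D\mathcal T|_{\xi'}-D\mathcal T|_\xi)(\dot z(\xi),Id)$ is bounded in $\|\cdot\|_2$ and tends to zero in each coordinate. So it tends to zero in $\|\cdot\|_3$. Applying $(Id-D_z\mathcal T|_{\xi'})^{-1}$ to it gives $\dot z(\xi')-\dot z(\xi)$, so $\dot z$ is continuous. ∎

### 3.2 One round of $k$ pulses

For the fixed point $z(\sigma,\xi)$ and $m\in\mathbb Z$, define $\xi^m\in W$ by $\xi^m_i=y_{mk+i}-\theta$ for $1\le i<k$. Thus $\xi^0=\xi$. We put $F_\sigma(\xi)=\xi^1$. By uniqueness, the fixed point shifted by $mk$ places is $z(\operatorname{sh}^{mk}\sigma,\xi^m)$. Hence
$$\xi^{m+1}=F_{\operatorname{sh}^{mk}\sigma}(\xi^m).$$
Let $e_i$ be the standard basis of $\mathbb R^k$, with indices modulo $k$, and let $v_i=e_i-e_{i-1}\in W$.

**Lemma 6.** *In $C^1(\Omega)$,*
$$F_\sigma(\xi)=\xi+\varepsilon\Bigl(\sum_{i=1}^k\sigma_{k+i}\bigl(g(\theta+\xi_i)-\tfrac r2\bigr)v_i+o(1)\Bigr). \tag{19}$$

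**Proof:** By (17), $\xi^1_i-\xi_i=\varepsilon(s_{k+i}-s_{k+i+1})$ for $i<k$. The coordinates of $\xi^1-\xi$ sum to zero, so $\xi^1-\xi=\varepsilon\sum_is_{k+i}v_i$.

By (18) and Proposition 5, $y_{k+i}=\theta+\xi_i+O(\varepsilon r)$ in $C^1$. For $\xi\in\Omega$ this number lies in $[\frac16,\frac56]$. Thus $x_{k+i}=g(\theta+\xi_i)+o(1)$ in $C^1$. Now use (10) and $\sum v_i=0$. ∎

### 3.3 Return to the phase space

**Definition 3.** A pair $(\sigma,\xi)$ is *admissible* if $\xi^m\in\Omega$ for all $m\in\mathbb Z$.

For any pair, the fixed point gives a train $(\sigma,x,\hat y,\varphi)$. Let $\iota(\sigma,\xi)\in C([-\tau,0])$ be $M$ times the right-hand side of (16), computed from this train. Only finitely many pulses enter. By Proposition 5 and Remark 2, $\iota$ is continuous, and it is $C^1$ in $\xi$.

**Lemma 7.** *If $(\sigma,\xi)$ is admissible, then $\iota(\sigma,\xi)\in S$ is the segment $N_0$ of the solution from Lemma 4, and*
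$$P^k(\iota(\sigma,\xi))=\iota(\operatorname{sh}^k\sigma,F_\sigma(\xi)). \tag{20}$$
*The map $\iota$ is injective on admissible pairs. If $(\sigma,\xi)$ is admissible for all $\xi$ in a compact $C^1$ submanifold $\mathcal M'\subset\Omega$, then $\iota(\sigma,\cdot)$ is a $C^1$ embedding of $\mathcal M'$.*

**Proof:** For an admissible pair, $y_{mk+i}=\theta+\xi_i^m+O(\varepsilon r)\in[\frac16,\frac56]$ for all $m$ and $1\le i\le k$. So $\hat y=y$, and the fixed point equation gives (12). Lemma 4 applies, and (20) follows by shifting time by $a_k$.

The segment $N_0$ determines the future of $N$. It also determines the past, step by step, through
$$bN(t-\tau)=1-N(t-r)-N'(t)/N(t).$$
So it determines the crossing times $a_n$. These determine $y_n$ and $s_n=a_n-a_{n-k}-\tau$, hence $\xi$ and, as $r>6$, also $\sigma$.

The value $N(t)$ is a $C^1$ function of $(t,N_0)$ for $t>0$ [26, Chapter 2]. The crossings at $a_1,\dots,a_k$ are transversal, so these times extend to $C^1$ functions on a neighbourhood of $N_0$ in $C([-\tau,0])$. On $\mathcal M'$ the $a_n$ depend continuously on $\xi$, and
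$$\xi_i=\varepsilon(M-a_{i+1}+a_i)-\theta,\qquad 1\le i<k.$$
Thus $\iota(\sigma,\cdot)|_{\mathcal M'}$ has local $C^1$ left inverses. It is therefore an injective immersion of a compact manifold. ∎

## 4 Geometric tools

In this section $k\ge3$. We fix a sequence of parameters in $\mathcal R_k(\delta_\nu)$ with $\delta_\nu\to0$ and $\theta_\nu\to\theta_*\in[\frac13,\frac23]$. We write $Z^t$ for the flow of a smooth vector field $Z$ on $\Omega$, and put $[Z_1,Z_2]=DZ_2\,Z_1-DZ_1\,Z_2$. The basic field is
$$Y(\xi)=\sum_{i=1}^kg(\theta_*+\xi_i)\,v_i.$$

### 4.1 Compositions of maps close to the identity

**Lemma 8.** *Let $\Omega_0\subset\Omega$ be compact, and let $Z^s$ be defined on $\Omega_0$ for $0\le s\le t$. Let $\Omega_1\subset\Omega$ be a compact neighbourhood of these trajectories. Assume that $h\to0$, that $nh\to t$, and that maps $F_1,\dots,F_n$ (depending on $h$) satisfy*
$$h^{-1}\max_j\|F_j-id-hZ\|_{C^1(\Omega_1)}\to0.$$
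*Then for small $h$ the successive images of $\Omega_0$ stay in $\Omega_1$, and $F_n\circ\dots\circ F_1\to Z^t$ in $C^1(\Omega_0)$.*

**Proof:** The maps $(\xi,A)\mapsto(F_j(\xi),DF_j(\xi)A)$ are steps of Euler's method for the smooth system $\xi'=Z(\xi)$, $A'=DZ(\xi)A$. Their local errors divided by $h$ tend to zero, uniformly for bounded $A$. The discrete Gronwall inequality gives the claim. ∎

### 4.2 A dense Lie algebra

**Lemma 9.** *The Lie algebra generated by $Y,v_1,\dots,v_k$ is dense in the smooth vector fields on $\Omega$, for $C^\infty$ convergence on compact sets.*

**Proof:** Let $\mathfrak g$ be its closure. It contains all constant fields, so it is closed under differentiation along vectors of $W$.

*Step 1.* Take distinct $i,j,l$ and $m\ge2$. Differentiate $Y$ once along $e_i-e_j$ and $m-1$ times along $e_i-e_l$. Only the $i$-th term survives, so $g^{(m)}(\theta_*+\xi_i)v_i\in\mathfrak g$.

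*Step 2.* We show that the $g^{(m)}$, $m\ge2$, span a dense subspace of $C^\infty(\theta_*-\frac18,\theta_*+\frac18)$. Let $\mu$ be a distribution with compact support in this interval that annihilates all of them. The function
$$R(z)=\langle\mu,(\cdot-z)^{-2}\rangle$$
is holomorphic off the support of $\mu$ and vanishes at infinity. Since $g''(y)=(y-1)^{-2}-y^{-2}$,
$$R(z+1)-R(z)=\langle\mu,g''(\cdot-z)\rangle.$$
All derivatives of the right-hand side vanish at $z=0$. By analytic continuation $R$ is $1$-periodic off the real axis, hence zero. Its expansion at infinity shows that all moments of $\mu$ vanish, so $\mu=0$. By the Hahn–Banach theorem, $\alpha(\xi_i)v_i\in\mathfrak g$ for every smooth function $\alpha$.

*Step 3.* Fix $i$ and $\alpha$, and put $Z_j=\alpha(\xi_i)(e_i-e_j)$. We know that $Z_{i-1}\in\mathfrak g$. If $j\ne i$ and $j-1\ne i$, then $[Z_j,\xi_jv_j]=-\alpha(\xi_i)v_j$, so
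$$Z_{j-1}=Z_j-[Z_j,\xi_jv_j].$$
By induction all $Z_j$ belong to $\mathfrak g$. Thus $\alpha(\xi_i)a\in\mathfrak g$ for every $a\in W$. In particular, $\mathfrak g$ contains all linear fields.

*Step 4.* The homogeneous polynomial fields of degree $m$ in $\mathfrak g$ form a finite dimensional space that is invariant under brackets with linear fields. It is therefore invariant under linear changes of variables with positive determinant. These act transitively on nonzero linear forms, because $\dim W\ge2$.

This space contains $\xi_1^ma$ for all $a\in W$. Hence it contains $\eta(\xi)^ma$ for all linear forms $\eta$ and all $a$. Such fields span all homogeneous fields of degree $m$. Since polynomial fields are dense, the proof is complete. ∎

### 4.3 Symbols as controls

**Definition 4.** Let $\Omega_0\subset\Omega$ be compact, and let $\Theta$ be a $C^1$ map from a neighbourhood of $\Omega_0$ into $\Omega$. We say that $\Theta$ is *attainable on $\Omega_0$* if there are words $\omega_\nu\in\{\pm1\}^{km_\nu}$ such that, uniformly over all $\sigma$ with $(\sigma_{k+1},\dots,\sigma_{k+km_\nu})=\omega_\nu$:

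- for large $\nu$, the points $\xi^1,\dots,\xi^{m_\nu}$ lie in $\Omega$ for all $\xi\in\Omega_0$;
- the map $\xi\mapsto\xi^{m_\nu}$ converges to $\Theta$ in $C^1(\Omega_0)$ as $\nu\to\infty$.

A field $Z$ is *attainable* if each $Z^t$, $t\in\mathbb R$, is attainable on every compact subset of its domain.

Concatenation of words shows that a composition of attainable maps is attainable, provided the second map is attainable on a compact neighbourhood of the image of the first. A diagonal argument shows that a $C^1$ limit of attainable maps, with values in $\Omega$, is attainable.

**Proposition 10.** *Every smooth vector field on $\Omega$ is attainable.*

**Proof:** We use (19) and $\sum v_i=0$. If the block $(\sigma_{k+1},\dots,\sigma_{2k})$ is $\pm(1,\dots,1)$, then
$$F_\sigma=id+\varepsilon(\pm Y+o(1)).$$
If the block has $-1$ in place $i$ and $1$ elsewhere, or is the negative of such a block, then
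$$F_\sigma=id+\varepsilon r(\pm v_i+O(1/r)).$$
Both estimates hold in $C^1(\Omega)$ as $\nu\to\infty$, whatever the other symbols are. Repeating a block and applying Lemma 8 with $h=\varepsilon$ or $h=\varepsilon r$ shows that $Y$ and the $v_i$ are attainable.

Let $Z_1$ and $Z_2$ be attainable. Their scalar multiples are attainable by definition. On compact sets, in $C^1$ and as $h\to0$,
$$Z_2^h\circ Z_1^h=id+h(Z_1+Z_2)+O(h^2),$$
$$Z_2^{-\sqrt h}\circ Z_1^{-\sqrt h}\circ Z_2^{\sqrt h}\circ Z_1^{\sqrt h}=id+h[Z_1,Z_2]+O(h^{3/2}).$$
By Lemma 8, $Z_1+Z_2$ and $[Z_1,Z_2]$ are attainable. Convergence of fields in $C^\infty$ implies convergence of their flows in $C^1$ on compact sets. So the attainable fields form a closed Lie algebra, and Lemma 9 applies. ∎

We also need the persistence of normally contracting manifolds.

**Theorem 11** (special case of Theorem 4.1 in [27]). *Let a smooth diffeomorphism $\widehat\Theta$ of $\Omega$ map a closed submanifold $\mathcal M$ onto itself. Suppose that, for some $c<1$, the map induced by $D\widehat\Theta$ on $T\Omega|_{\mathcal M}/T\mathcal M$ has norm less than $c$, while $|D\widehat\Theta\,v|\ge c|v|$ for $v\in T\mathcal M$. Then every map sufficiently $C^1$-close to $\widehat\Theta$ near $\mathcal M$ maps $j(\mathcal M)$ diffeomorphically onto itself, for some $C^1$ embedding $j$. As the map tends to $\widehat\Theta$, the embedding $j$ tends to the inclusion in $C^1$.*

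## 5 Applications

### 5.1 Symbolic dynamics

**Theorem 12.** *There is $\delta>0$ such that for every $(r,b,\tau)\in\mathcal R_1(\delta)$ there is a topological embedding $\iota:\Sigma\to S$ with*
$$P\circ\iota=\iota\circ\operatorname{sh}.$$
*The solution through $\iota(\sigma)$ is positive and bounded on $\mathbb R$. The time between its visits to $S$ with numbers $n-1$ and $n$ is within $3$ of $\tau$ if $\sigma_n=1$, and within $3$ of $\tau+r$ if $\sigma_n=-1$.*

*In particular, (1) has infinitely many periodic orbits, and a compact invariant set with topological entropy at least $\ln2/(\tau+r+3)$.*

**Proof:** For $k=1$ we have $W=\Omega=\{0\}$, so every pair $(\sigma,0)$ is admissible. By Lemma 7, $\iota(\sigma)=\iota(\sigma,0)$ is a continuous injection of the compact space $\Sigma$, and it conjugates $\operatorname{sh}$ to $P$. The return times are $a_n-a_{n-1}=\tau+s_n$, and (10) gives their values.

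On the union of these orbits, the semiflow is a suspension of the shift with roof function at most $\tau+r+3$. Abramov's formula gives the bound on the entropy. ∎

### 5.2 Universality

**Theorem 13.** *Let $\mathcal M$ be a closed smooth manifold of dimension $d$, let $\mathcal U$ be a nonempty open subset of $\mathrm{Diff}^1(\mathcal M)$, and let $k\ge2d+3$. There is $\delta>0$ such that for every $(r,b,\tau)\in\mathcal R_k(\delta)$ there are an integer $\ell\ge1$, a map $\widetilde\Theta\in\mathcal U$ and a $C^1$ embedding $\mathbf i:\mathcal M\to S$ with*
$$P^\ell\circ\mathbf i=\mathbf i\circ\widetilde\Theta.$$

**Proof:** If the theorem fails, there is a sequence of parameters with $\delta_\nu\to0$ for each of which the conclusion fails. We may assume that $\theta_\nu\to\theta_*$, so Section 4 applies. We will show that the conclusion holds for large $\nu$.

*The target map.* Choose a smooth $\Theta\in\mathcal U$ and embed $\mathcal M$ in $\Omega$. The set $\Omega$ is diffeomorphic to $\mathbb R^{k-1}$, and $k-1\ge2d+2$. By Whitney's general position argument, the inclusion and $\Theta:\mathcal M\to\Omega$ are isotopic embeddings. By the isotopy extension theorem [28, Chapter 8], $\Theta$ extends to the time-one map $\Theta_1$ of a compactly supported time-dependent field on $\Omega$.

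Freezing time on short intervals shows that $\Theta_1$ is a $C^1$ limit of compositions of flows of compactly supported fields. By Proposition 10, it is attainable on every compact set.

Let $\Omega_0$ be a compact tubular neighbourhood of $\mathcal M$, with nearest point projection $\pi$. Let $Z$ be a compactly supported field equal to $\pi(\xi)-\xi$ on $\Omega_0$. The map $\widehat\Theta=\Theta_1\circ Z^t$ is attainable on $\Omega_0$ and equals $\Theta$ on $\mathcal M$. Its derivative on the normal bundle is bounded by a constant times $e^{-t}$. We fix $t$ so large that Theorem 11 applies.

*The symbols.* Take the words $\omega_\nu$ that attain $\widehat\Theta$ on $\Omega_0$, and put $\ell=km_\nu$. Let $\sigma$ be the $\ell$-periodic sequence with $(\sigma_{k+1},\dots,\sigma_{k+\ell})=\omega_\nu$. The maps $F:\xi\mapsto\xi^{m_\nu}$ converge to $\widehat\Theta$ in $C^1(\Omega_0)$.

By Theorem 11, for large $\nu$ the map $F$ has an invariant manifold $\mathcal M'=j(\mathcal M)\subset\Omega_0$. The diffeomorphisms $\widetilde\Theta=j^{-1}\circ F\circ j$ converge to $\Theta$ in $C^1$, so they eventually lie in $\mathcal U$.

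*Admissibility.* Let $\xi\in\mathcal M'$. Since $\operatorname{sh}^\ell\sigma=\sigma$ and $F(\mathcal M')=\mathcal M'$, the first condition of Definition 4 gives $\xi^m\in\Omega$ for all $m\ge0$.

For each $n\ge1$ we can write $\xi=F^n(\xi')$ with $\xi'\in\mathcal M'$. By uniqueness in Proposition 5, $z(\sigma,\xi)$ is $z(\sigma,\xi')$ shifted by $n\ell$ places. Hence $\xi^m\in\Omega$ for $m\ge-nm_\nu$ as well. Thus $(\sigma,\xi)$ is admissible.

By Lemma 7, $\mathbf i=\iota(\sigma,j(\cdot))$ is a $C^1$ embedding into $S$. Applying (20) $m_\nu$ times gives $P^\ell\circ\mathbf i=\mathbf i\circ\widetilde\Theta$. ∎

**Corollary 14.** *Let $\Theta$ be a $C^1$ structurally stable diffeomorphism of a closed $d$-manifold, for example an Anosov diffeomorphism. For all large $r$, the equation*
$$N'(t)=N(t)\Bigl(1-N(t-r)-2r^2e^{-2r}N\bigl(t-(2d+3)(e^r-r^2)\bigr)\Bigr)$$
*has an embedded $C^1$ manifold in $S$ on which an iterate of $P$ is topologically conjugate to $\Theta$.*

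**Proof:** Apply Theorem 13 to a neighbourhood $\mathcal U$ of $\Theta$ that consists of maps conjugate to $\Theta$. ∎

Products of hyperbolic automorphisms of the two-torus give, in this way, chaotic invariant sets of (1) with arbitrarily many expanding directions.

### 5.3 A comment on the scope of the results

In (3) the weight $b$ is exponentially small and the delay $\tau$ is exponentially large in $r$. So a very weak second feedback loop already destroys the Poincaré–Bendixson property. The proofs say nothing about moderate parameters, such as the equal weights simulated in [6], and we have not computed the threshold $\delta$.

We do not claim that the invariant sets attract. The approximation in Theorem 13 is proved in the $C^1$ topology only. It remains open whether every robust attractor occurs as an attractor of (1).
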